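\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\def\CC{{\mathcal C}}
\def\CE{{\mathcal E}}
\def\CG{{\mathcal G}}
\def\CL{{\mathcal L}}
\def\CO{{\mathcal O}}
\def\CW{{\mathcal W}}
\def\CY{{\mathcal Y}}
\def\Fh{{\mathfrak h}}
\def\bA{{\mathbb A}}
\def\bF{{\mathbb F}}
\def\bG{{\mathbb G}}
\def\bP{{\mathbb P}}
\def\bQ{{\mathbb Q}}
\def\bW{{\mathbb W}}
\def\bZ{{\mathbb Z}}
\def\proj{\operatorname{(proj)}}
\def\HHH{\operatorname{H}}
\def\Hom{\operatorname{Hom}}
\def\sHom{\underline{\operatorname{Hom}}}
\def\Ext{\operatorname{Ext}}
\def\Pic{\operatorname{Pic}}
\def\Lie{\operatorname{Lie}}
\def\rank{\operatorname{rank}}
\def\im{\operatorname{im}}
\def\ch{\operatorname{ch}}
\def\hgt{\operatorname{ht}}
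\def\St{\operatorname{St}}

\title[Finite generation for endotrivial modules]
{Finite generation of the group of endotrivial modules
for a finite group scheme}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The endotrivial modules of a finite group form a finitely generated
abelian group. We prove that the same holds for every finite group scheme,
over any field of positive characteristic, and that the torsion-free rank
is the Picard number of the projective support variety. In odd
characteristic we determine the group for all unipotent finite group
schemes. In every characteristic we compute it for all Frobenius kernels of
reductive groups and of their maximal unipotent subgroups.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite group scheme over a field $k$ of characteristic $p>0$.
A finite dimensional $kG$-module $M$ is endotrivial if $M\otimes M^*$ is the
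direct sum of $k$ and a projective module. Up to projective summands, these
modules form an abelian group $T(G)$ under the tensor product. It is the
group of invertible objects of the stable module category.

For finite groups $T(G)$ is well understood. Dade \cite{Da} computed it for
abelian $p$-groups, Puig \cite{Pu} proved that it is finitely generated, and
Carlson and Th\'evenaz \cite{CT1,CT2} determined it for all $p$-groups.
Balmer \cite{Bal} showed that it is rationally isomorphic to the Picard group
of the projective support variety $\Pi(G)$.

The study of $T(G)$ for group schemes was begun by Carlson and Nakano
\cite{CN1}. They proved that a unipotent $G$ has only finitely many
endotrivial modules of each dimension, and in \cite{CN2} they removed the
unipotence hypothesis. They also computed $T(U_1)$, for $U$ a maximal
unipotent subgroup of a semisimple group, and $T((SL_2)_1)$. Benson and
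Carlson \cite{BC} showed that $\Omega(k)$ generates the group for every
unipotent restricted Lie algebra if $p\geq5$. Chang and Farnsteiner \cite{CF}
extended this to $p\geq 3$ and, allowing twists by characters, to
supersolvable algebras. Pan and Yan \cite{PY} treated the subalgebras $A(n)$
of the Steenrod algebra. To our knowledge, four questions from
\cite[Sections 9, 10]{CN1} have remained open. Is $T(G)$ always finitely
generated? Does Balmer's isomorphism hold for group schemes? Is $T(U_r)$
generated by $\Omega(k)$ for $r\geq2$? What is $T(G_r)$ for $G$ reductive?
In this paper we answer all four.

The paper is organized as follows. Section 2 collects the results that we
quote. In Section 3 we construct a projective variety $\bW$ of $p$-points
which is finite over $\Pi(G)$. An endotrivial module gives a line bundle on
$\bW$, and in Section 4 we show that the numerical class of this bundle
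bounds the dimension of the module. It follows that \emph{$T(G)$ is finitely
generated for every finite group scheme $G$} (Theorem \ref{fg}). As in Puig's
proof, a dimension bound is combined with finiteness in each dimension. The
new point is that a finite list of elementary abelian subgroups is replaced
by coherent cohomology on $\bW$.

Section 5 concerns unipotent group schemes in odd characteristic. We prove
that $T(G)$ is free abelian unless $\Pi(G)$ is a point, and that it is
generated by $\Omega(k)$ whenever $G$ is infinitesimal (Theorem \ref{unip}).
This extends the theorem of \cite{BC,CF} on unipotent algebras from height
one to all heights. In Sections 6 and 7 we compute $T(U_r)$ and $T(G_r)$ for
all $p$ and $r$. For $G$ semisimple and simply connected of rank at least
two, both groups are infinite cyclic, except for $SL_3$ with $p=2$ and $r=1$.
On the other hand, $T((SL_2)_r)\cong\bZ^2$ for $r\geq2$. In Section 8 we
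return to arbitrary finite group schemes and prove that
\[
T(G)\otimes\bQ\ \cong\ \Pic(\Pi(G))\otimes\bQ ,
\]
so that the rank of $T(G)$ is the Picard number of $\Pi(G)$ (Theorem
\ref{rank}). The last section records what is left open.

\section{Notation and preliminaries}

The field $k$ is algebraically closed, except in Theorems \ref{fg} and
\ref{rank}. Modules are finite dimensional unless we say otherwise. We call
$M$ \emph{trivial on} a subgroup scheme $H$ if $M|_H\cong k\oplus\proj$.
References to \cite{CN1,CN2} use the numbering of the arXiv versions.

Let $\Pi(G)=\operatorname{Proj}\HHH^{ev}(G,k)$, a projective scheme by
\cite{FS}. If it is empty, then $kG$ is semisimple and $T(G)=0$, so we assume
that it is not. A $\pi$-point is a flat algebra map $K[t]/(t^p)\to KG$, for a
field $K\supseteq k$, which factors through the group algebra of an abelian
unipotent subgroup scheme of $G_K$. It is a $p$-point if $K=k$. We identify
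it with the image of $t$. Restriction in cohomology assigns to it a point of
$\Pi(G)$, called its class, and every point is a class
\cite[Theorem 3.6]{FP1}. We use the following facts.

\begin{thm}\label{known}
\begin{itemize}
\item[(a)] A $kG$-module of any dimension is projective if it is free along
one $\pi$-point from each class \cite[Theorem 5.3]{BIKP}.
\item[(b)] If a $\pi$-point has maximal Jordan type on a module, then every
$\pi$-point in its class has the same Jordan type on that module
\cite[Section 4]{FPS}.
\item[(c)] A module is endotrivial if and only if its Jordan type at every
$\pi$-point has the form $[1]+n[p]$ or $[p-1]+n[p]$ \cite[Theorem 5.6]{CFP}.
\item[(d)] If $G$ is abelian and unipotent, then $T(G)$ is generated by
$\Omega(k)$ \cite{Da}, \cite[Lemma 3.3]{CN1}. It is infinite unless $\Pi(G)$
is a point, in which case it has order at most two.
\item[(e)] There are finitely many endotrivial modules of each dimension
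$n$. If $M$ is an indecomposable one, then the modules $M\otimes\chi$, with
$\dim\chi=1$, form an open subset of the variety of $n$-dimensional
representations of $kG$ \cite[Lemma 2.3, Theorem 2.4]{CN2}.
\end{itemize}
\end{thm}

A group scheme is \emph{elementary} if it has the form
$\CE=\bG_{a(s)}\times E$, with $E$ an elementary abelian $p$-group. Let
$u_0,\dots,u_{s-1}\in k\bG_{a(s)}$ be dual to the monomials
$x,x^p,\dots,x^{p^{s-1}}$, and let $g_1,\dots,g_n$ be a basis of $E$. Then
$k\CE$ is a polynomial algebra in the $u_i$ and the $g_j-1$, modulo their
$p$th powers. If $J$ is its radical, then the $p$-points are the elements of
$J\setminus J^2$. Two of them have the same class if and only if they are
proportional modulo $J^2$. Those along which a given module is not free form,
together with $0$, a closed cone in $J/J^2$, the rank variety of the module.

The next lemma is a variant of \cite[Theorem 4.1]{CN2}.

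\begin{lemma}\label{rigid}
Let $M$ be an endotrivial $kG$-module, and let $\Gamma$ be the identity
component of the automorphism group of the algebra $kG$. Then
$M^\gamma\cong M$ for all $\gamma\in\Gamma$.
\end{lemma}

\begin{proof}
The group $\Gamma$ fixes each of the finitely many indecomposable
projectives, so we may assume that $M$ is indecomposable. The stabilizer of
the isomorphism class of $M$ is a constructible, hence closed, subgroup. By
Theorem \ref{known}(e), finitely many of its cosets cover a nonempty open
subset of $\Gamma$. So it is all of $\Gamma$.
\end{proof}

\section{A projective variety of $p$-points}

An infinitesimal group scheme has a universal $p$-nilpotent operator
\cite{SFB,FP2}. To obtain one for all finite group schemes, we need shifted
cyclic subgroups that do not depend on the choice of a basis. For $E$
elementary abelian, put $V_E=E\otimes_{\bF_p}k$. We identify $V_E$ with
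$J/J^2$ by $g\mapsto g-1$, where $J$ is the radical of $kE$.

\begin{lemma}\label{section}
There are closed cones $S_E\subseteq J$ such that $S_E\to V_E$ is bijective
and every injective homomorphism $E'\to E$ carries $S_{E'}$ into $S_E$.
\end{lemma}

\begin{proof}
Put $S_1=0$, and let $E$ have rank $n\geq1$. Regard the elements $\chi$ of
$\Hom(E,\bF_p)$ as linear forms on $V_E$. For $v\in V_E$ and $1\neq g\in E$,
set
\[
P_g(v)=\prod_{\chi(g)=1}\chi(v),\qquad
\sigma_E(v)=-\sum_{g\neq1}P_g(v)\,(g-1).
\]
The map $\sigma_E$ is homogeneous of degree $p^{n-1}$. Let $F$ be the
Frobenius map of $V_E$. Suppose that $v\in V_{E'}$ for a subgroup $E'$ of
rank $m\geq1$. If $g\notin E'$, then some $\chi$ with $\chi(g)=1$ vanishes on
$E'$, so $P_g(v)=0$. Moreover, each character of $E'$ has $p^{n-m}$
extensions to $E$. Hence
\begin{equation}\label{compat}
\sigma_E(v)=\sigma_{E'}(F^{n-m}v).
\end{equation}

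We claim that $\sigma_E(v)\equiv F^{n-1}v$ modulo $J^2$. For $n=1$ and
$\psi\neq0$ in $\Hom(E,\bF_p)$, we have $P_g(v)\psi(g)=\psi(v)$ for each of
the $p-1$ elements $g\neq1$, and the claim follows. For $n\geq2$, both sides
are homogeneous of degree $p^{n-1}$. By \eqref{compat} and induction they
agree on the $(p^n-1)/(p-1)>p^{n-1}$ hyperplanes $V_{E'}$, so they are equal.

In particular, $\sigma_E$ vanishes only at $0$, so its image $S_E$ is a
closed cone. The required properties follow from the claim and
\eqref{compat}.
\end{proof}

Write $G=G^0\rtimes\tau$, where $\tau=G(k)$, and fix $r\geq1$ at least the
height of $G^0$. For an elementary abelian $p$-subgroup $E\subseteq\tau$,
possibly trivial, let $G^{0,E}$ be its centralizer in $G^0$. Define
\[
\CW_E=\{\phi_*(u_{r-1})+y\ \mid\ \phi\in\Hom(\bG_{a(r)},G^{0,E}),\
y\in S_E\}\subseteq kG .
\]
Let $\CW=\bigcup_E\CW_E$.

\begin{prop}\label{W}
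The set $\CW$ is a closed cone, stable under conjugation by $\tau$. Let
$\bW\subseteq\bP(kG)$ be the associated reduced projective scheme.
\begin{itemize}
\item[(a)] For $K\supseteq k$ algebraically closed, each nonzero
$w\in\CW(K)$ is a $\pi$-point of an elementary subgroup scheme of $G_K$.
\item[(b)] There is a surjective morphism $q:\bW\to\Pi(G)$ which sends $w$ to
its class. Its fibers over closed points are the $\tau$-orbits.
\end{itemize}
\end{prop}

\begin{proof}
The homomorphisms $\phi$ form an affine variety whose coordinate ring is
positively graded by the action of $\bG_m$ on $\bG_{a(r)}$ \cite{SFB}. A
nontrivial $\phi$ is the composite of a power of the Frobenius map with an
embedding of some $\bG_{a(s)}$, and it sends $u_{r-1}$ to $u_{s-1}$. So the
homogeneous map $\phi\mapsto\phi_*(u_{r-1})$ vanishes only at the origin, and
its image is a closed cone. Since $kG^0\cap kE=k$, the sum $\CW_E$ is a closed
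cone too. It is clear that $\tau$ permutes the $\CW_E$. A nonzero element of
$\CW_E$ lies in the radical of $k(\bG_{a(s)}\times E)$ but not in its square.
The same holds over $K$, and this proves (a).

Let $R=k[\CW]$. The universal point of $\CW$ gives an augmented algebra map
$R[t]/(t^p)\to R\otimes kG$, and hence a ring homomorphism
\[
\HHH^{ev}(G,k)\longrightarrow\Ext^{ev}_{R[t]/(t^p)}(R,R)=R[\zeta]
\xrightarrow{\ \zeta\mapsto1\ }R .
\]
It takes degree $2i$ to degree $pi$, and by (a) it defines a morphism $q$ on
all of $\bW$. By \cite[Theorem 5.2]{SFB}, Lemma \ref{section} and the
K\"unneth formula, the points of $\bP(\CW_E)$ correspond bijectively to those
of $\Pi(G^{0,E}\times E)$. Let $\Pi_E$ be the complement in the latter space
of the $\Pi(G^{0,E}\times E')$ with $E'\subsetneq E$. By Lemma \ref{section},
each point of $\bW$ belongs to some $\Pi_E$. The Quillen decomposition
\cite[Theorem 4.12]{FP1} states that $\Pi(G)$ is the disjoint union of the
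sets $\Pi_E/N_\tau(E)$, with $E$ running over conjugacy classes. This
gives (b).
\end{proof}

\section{Finite generation}

The tautological section $\Theta$ of $kG\otimes\CO_\bW(1)$ satisfies
$\Theta^p=0$. Put $d_{2i}=pi$ and $d_{2i+1}=pi+1$. For a $kG$-module $M$ of
any dimension, let $\CC(M)$ be the complex of sheaves on $\bW$ with
\[
\CC^n(M)=M\otimes\CO(d_n)\qquad(n\in\bZ),
\]
whose differential is $\Theta$ in even degrees and $\Theta^{p-1}$ in odd
degrees. For an integral closed subscheme $Y\subseteq\bW$ and $j\in\bZ$, let
$h^n_{Y,j}(M)$ be the $n$th hypercohomology of $\CC(M)\otimes\CO_Y(j)$. We
compute it with the \v Cech complex of a finite affine cover. There is a
spectral sequence
\begin{equation}\label{ss}
\HHH^a\bigl(Y,\mathcal H^b(\CC(M)\otimes\CO_Y(j))\bigr)\Longrightarrow
h^{a+b}_{Y,j}(M),\qquad 0\leq a\leq\dim Y .
\end{equation}
So $h^n_{Y,j}(M)$ is finite dimensional if $M$ is.

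\begin{prop}\label{bound}
There are finitely many triples $(Y_i,j_i,n_i)$ such that every $kG$-module
$M$ without projective summands satisfies
\[
\dim M\ \leq\ \dim kG\cdot\sum_i\dim h^{n_i}_{Y_i,j_i}(M).
\]
\end{prop}

\begin{proof}
We first represent the functors $h^n_{Y,j}$. Let $P$ be the total \v Cech
complex of $\CC(kG)\otimes\CO_Y(j)$. It is a complex of free right
$kG$-modules, and $h^n_{Y,j}(M)=\HHH^n(P\otimes_{kG}M)$. Since $\pi$-points
are flat, the complex of vector bundles $\CC(kG)\otimes\CO_Y(j)$ is exact on
every fiber. Hence it is exact, and $P$ is acyclic. As $kG$ is
self-injective, $P$ is the direct sum of a contractible complex and a minimal
complex $Q$ of projective modules. For $S$ simple,
$Q^n\otimes_{kG}S=h^n_{Y,j}(S)$ is finite dimensional. So each $Q^n$ is
finitely generated. Then $\Hom_{kG}(Q,kG)$ is a complete resolution of a
finite dimensional module $D_{Y,j}$, and
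\[
h^n_{Y,j}(M)\cong\sHom_{kG}(D_{Y,j},\Omega^{-n}M)
\]
for modules $M$ of any dimension.

Next suppose that $h^n_{Y,j}(M)=0$ for all $Y$, $j$ and $n$. Fix $Y$, with
function field $K$, and a linear form $f$ which is not zero on $Y$. Pass to
the direct limit over $j$ along multiplication by $f$. We find that the
sections of $\CC(M)\otimes\CO_Y$ over the affine set $\{f\neq0\}$ form an
exact complex. This complex stays exact on extending scalars to
$\overline K$. That is, $M\otimes\overline K$ is free along the $\pi$-point
$\Theta/f$, whose class is the image under $q$ of the generic point of $Y$.
Every point of $\Pi(G)$ arises in this way, so $M$ is projective by Theorem
\ref{known}(a).

Thus the compact objects $D_{Y,j}$ generate the stable category of all
$kG$-modules. By \cite[Theorem 2.1]{Ne}, the thick subcategory that they
generate contains every finite dimensional module.

Now consider the modules $N$ for which there is a finite list of triples with
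\[
\dim\sHom_{kG}(N,M)\leq\sum_i\dim h^{n_i}_{Y_i,j_i}(M)\quad\text{for all }M.
\]
They include the $D_{Y,j}$, and they are closed under shifts, cones and
direct summands. So $N=kG/\operatorname{Rad}kG$ is one of them. If $M$ has no
projective summands, then no nonzero map from a simple module to $M$ factors
through a projective. Hence $\sHom_{kG}(N,M)\cong\operatorname{Soc}M$.
Finally, $M$ embeds in the injective hull of its socle, so
$\dim M\leq\dim kG\cdot\dim\operatorname{Soc}M$.
\end{proof}

Let $T^+(G)$ be the subgroup of classes $[M]\in T(G)$ with $\dim M\equiv1$
modulo $p$. It has index at most two. Such an $M$ has Jordan type $[1]+n[p]$
at every point of the reduced scheme $\bW$. So $\Theta$ and $\Theta^{p-1}$
have constant rank, and
\[
\CL_M=\mathcal H^0(\CC(M))=\ker\Theta/\im\Theta^{p-1}
\]
is a line bundle which depends only on $[M]$. For infinitesimal $G$, bundles
of this kind were introduced by Friedlander and Pevtsova \cite{FP2}. The
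inclusion $\ker\Theta\subseteq\ker\Theta^{p-1}$ induces an isomorphism
$\CL_M(1)\cong\mathcal H^1(\CC(M))$, as one checks on fibers. By constancy of
rank, the cohomology sheaves commute with restriction to $Y$. Thus
\begin{equation}\label{sheaves}
\mathcal H^b(\CC(M)\otimes\CO_Y(j))\cong\CL_M(d_b+j)|_Y .
\end{equation}

For a projective scheme $X$, let $N^1(X)$ be the quotient of $\Pic(X)$ by the
numerically trivial bundles, that is, those of degree zero on every curve.
This group is finitely generated and free, and the numerically trivial
bundles form a bounded family \cite[Sections 4, 5]{Kl}.

\begin{lemma}\label{hom}
The map $\delta:T^+(G)\to N^1(\bW)$ given by $[M]\mapsto[\CL_M]$ is a
homomorphism.
\end{lemma}

\begin{proof}
Let $\Delta$ be the coproduct of $kG$. On $\bW\times\bA^1$, consider the
operator
\[
\Theta_c=(1-c)(\Theta\otimes1+1\otimes\Theta)+c\,\Delta(\Theta)
\qquad(c\in\bA^1)
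\]
acting on $M\otimes N$. Let $w\in\CW$ be a $p$-point of the elementary
subgroup scheme $\CE$, and let $J$ be the radical of $k\CE$. Then
$\Delta(w)-w\otimes1-1\otimes w\in J\otimes J$. So the values of $\Theta_c$
at $w$ are $p$-points of $\CE\times\CE$, all in the same class. For $c=0$ the
Jordan type on $M\otimes N$ is $[1]+n[p]$, which is maximal. By Theorem
\ref{known}(b) the type is the same for all $c$. Hence
$\ker\Theta_c/\im\Theta_c^{p-1}$ is a line bundle on $\bW\times\bA^1$. At
$c=1$ it is $\CL_{M\otimes N}$. At $c=0$ the tensor product of kernel
elements identifies it with $\CL_M\otimes\CL_N$. So these two bundles have
the same degree on every curve.
\end{proof}

\begin{prop}\label{finker}
The kernel of $\delta$ is finite.
\end{prop}

\begin{proof}
Represent a class in the kernel by a module $M$ without projective summands.
By Proposition \ref{bound}, \eqref{ss} and \eqref{sheaves},
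\[
\dim M\leq\dim kG\cdot\sum_i\sum_{a=0}^{\dim Y_i}
\dim\HHH^a\bigl(Y_i,\CL_M(d_{n_i-a}+j_i)|_{Y_i}\bigr).
\]
The bundles $\CL_M$ which occur lie in a bounded family. By semicontinuity,
the right side is bounded independently of $M$. Now apply Theorem
\ref{known}(e).
\end{proof}

We can now prove the main result of the paper.

\begin{thm}\label{fg}
Let $G$ be a finite group scheme over any field $k$ of characteristic $p>0$.
Then $T(G)$ is finitely generated.
\end{thm}

\begin{proof}
The map $T(G)\to T(G_{\bar k})$ is injective by the Noether--Deuring theorem,
so we may assume that $k=\bar k$. Then $T^+(G)$ has finite index in $T(G)$,
and it maps with finite kernel to the finitely generated group $N^1(\bW)$.
\end{proof}

\section{Unipotent finite group schemes}

In this section $G$ is unipotent and, except in Theorem \ref{unip}, we assume
that $G^0\neq1$. Then $G$ fixes a nonzero $z\in\Lie(G)$ with $z^{[p]}=0$. So
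$G$ has a central subgroup $Z\cong\bG_{a(1)}$ with $kZ=k[z]/(z^p)$. For a
$kG$-module $M$, let $\hat M=z^{p-1}M$, which is a module for $G/Z$. The
following criterion is the one used in the proof of \cite[Theorem 4.6]{CN1}.

\begin{lemma}\label{hat}
Suppose that $M$ is trivial on $Z$, and let $Z\subseteq H\subseteq G$. Then
$M$ is trivial on $H$ if and only if $\hat M$ is projective over $H/Z$.
\end{lemma}

\begin{proof}
Let $u\in kH$ lift a generator of the socle of $k(H/Z)$. Then $uz^{p-1}$
generates the socle of $kH$. So $m=\dim u\hat M$ is the rank of a maximal
free summand both of $M|_H$ and of $\hat M|_{H/Z}$ \cite[Lemma 2.1]{CN1}.
Since $\dim M=1+p\dim\hat M$, each of the two conditions says that
$\dim\hat M=m\dim k(H/Z)$.
\end{proof}

For the rest of the section $p$ is odd. Let
$\omega(x,y)=((x+y)^p-x^p-y^p)/p$.

\begin{lemma}\label{normal}
Every central extension of $\bG_{a(s)}$ by $\bG_{a(1)}$ has the form
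\[
\{(x,t)\mid x^{p^s}=0,\ t^p=m(x)\},\qquad
(x,t)(y,t')=(x+y,\,t+t'+f(x,y)),
\]
where $f(x,y)=a\,\omega(x,y)^{p^{s-1}}+x^{p^{s-1}}\ell(y)$. Here $a\in k$,
and $m$ and $\ell$ are additive polynomials with $\deg\ell<p^{s-1}$.
\end{lemma}

\begin{proof}
Push the extension out along $\bG_{a(1)}\subseteq\bG_a$. The result is
described by a Hochschild cocycle $f$. By \cite[I.4.27]{Jan}, the cocycles
$\omega^{p^i}$ and $x^{p^i}y^{p^j}$, for $0\leq i<s$ and $0\leq j<i$,
represent a basis of $\HHH^2(\bG_{a(s)},k)$. We take $f$ in their span. The
original extension is the kernel of a homomorphism $(x,t)\mapsto t^p-m(x)$ to
$\bG_a$, and so $f^p=m(x+y)-m(x)-m(y)$. Taking $p$th powers kills the basic
cocycles with $i=s-1$ and sends the others to distinct basic cocycles. Since
$f^p$ is a coboundary, only those with $i=s-1$ occur in $f$. Then $f^p=0$, so
$m$ is additive.
\end{proof}

\begin{prop}\label{detect}
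Let $M$ be an endotrivial $kG$-module which is trivial on $Z$ but not on $G$.
Then $M$ is nontrivial on an abelian subgroup scheme $H\supseteq Z$ of one of
the following kinds.
\begin{itemize}
\item[(a)] $H=Z\times E$, with $E\neq1$ an elementary abelian $p$-group.
\item[(b)] $H/Z\cong\bG_{a(1)}$ and $kH=k[z,u]/(z^p,u^p)$.
\end{itemize}
\end{prop}

\begin{proof}
By Lemma \ref{hat}, $\hat M$ is not projective. Choose a minimal elementary
subgroup scheme $\bar H=\bG_{a(s)}\times E$ of $G/Z$ on which it is not
projective. The preimage of $\bar H$ is $H=H^0\rtimes E$, and $M$ is
nontrivial on $H$. If $s=0$, then (a) holds. So let $s\geq1$, and let $V$ be
the rank variety of $\hat M|_{\bar H}$. By minimality, $V$ contains a vector
$w$ whose $u_{s-1}$-coordinate is $1$.

By Lemma \ref{rigid}, $V$ is stable under any connected family of algebra
automorphisms of $kH$ which contains the identity and preserves the ideal
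$(z)$. We use such families to move $w$.

Suppose that $s\geq2$. Write $H^0$ as in Lemma \ref{normal}, put
$\xi=x^{p^{s-1}}$, and let $\ell_0$ and $m_0$ be the linear coefficients of
$\ell$ and $m$. For $b\in k$ and $c=b^p$, set
\[
\theta_b(x,t)=\bigl(x+c\xi,\ \
t+\tfrac12c\,\ell_0\,\xi^2+b\,m_0^{1/p}x^{p^{s-2}}\bigr).
\]
We have $\xi^p=0$, so $m(x+c\xi)=m(x)+cm_0\xi$, and $\theta_b$ preserves the
equation $t^p=m(x)$. The substitution $x\mapsto x+c\xi$ fixes $\xi$. Made in
both variables, it changes $f$ by $c\,\ell_0(xy)^{p^{s-1}}$, which is the
coboundary of $\frac12c\,\ell_0\xi^2$. Hence $\theta_b$ is an automorphism of
$H^0$ fixing $Z$.

An element of $E$ acts trivially on $Z$ and on $H^0/Z$. Since
$\Hom(\bG_{a(s)},\bG_{a(1)})=k\xi$, it acts by
$(x,t)\mapsto(x,t+a\xi)$ for some $a\in k$. This commutes with $\theta_b$, so
$\theta_b$ extends to $H$, fixing $E$. The induced map on the radical of
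$k\bar H$ modulo its square takes $w$ to $w+cu_0$. Thus $V$ contains all the
$w+cu_0$, and so it contains $u_0$. This contradicts the minimality of
$\bar H$.

Therefore $s=1$, and $H^0$ is abelian by Lemma \ref{normal}. Apply that lemma
to the Cartier dual of $H^0$, whose coordinate ring is $kH^0$. We obtain
\[
kH^0=k[z,u]/(z^p,\,u^p-\epsilon z),\qquad gug^{-1}=u+a(g)z\quad(g\in E),
\]
where $\epsilon,a(g)\in k$ and $u$ lifts $u_0$. Write $w=u_0+v$, with $v$ in
the radical of $kE$.

Suppose that $\epsilon\neq0$, and put $y=u+v$. We have $[u,v]\in z\,kE$. So
every commutator of length at least three in $u$ and $v$ lies in $z^2kH$. By
Jacobson's formula, $y^p\in\epsilon z+z^2kH$. Thus $y^p$ is the product of
the central element $z$ and a unit, and it has the same Jordan type
$[1]+n[p]$ on $M$ as $z$. A Jordan block for $y$ of size $ip+j$, with
$0\leq j<p$, splits under $y^p$ into $j$ blocks of size $i+1$ and $p-j$
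blocks of size $i$. Because $p$ is odd, $y$ must have one block of size $1$
and all others of size $p^2$. Then $\hat M=y^{p(p-1)}M$ is free along $w$, a
contradiction.

So $\epsilon=0$. Multiplying both $z$ and $u$ by $c\in k^\times$, and fixing
$E$, now defines an algebra automorphism of $kH$. Hence $V$ contains all the
$cu_0+v$, and so it contains $u_0$. By minimality $E=1$, and (b) holds.
\end{proof}

Let $\Fh$ be a restricted Lie algebra, and let $\eta$ be a class of degree
two in its restricted cohomology. For $y\in\Fh$ with $y^{[p]}=0$, the
restriction of $\eta$ along $t\mapsto y$ is a scalar $\eta(y)$ times the
standard generator. This is a homogeneous polynomial function of $y$. Put
\[
\CY(\Fh,\eta)=\{[y]\in\bP(\Fh)\mid y^{[p]}=0,\ \eta(y)=0\}.
\]

\begin{lemma}\label{conn}
If $\Fh$ is unipotent, then $\CY(\Fh,\eta)$ is connected or empty.
\end{lemma}

\begin{proof}
We use induction on $\dim\Fh$. Choose a central $e\neq0$ with $e^{[p]}=0$. If
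$y^{[p]}=0$, then $y$ and $e$ span an abelian subalgebra with zero $p$-map.
As $p$ is odd, products of classes of degree one vanish on its lines, so
$\eta(y+ce)=\eta(y)+c^p\eta(e)$. If $\eta(e)=0$, it follows that any point of
$\CY(\Fh,\eta)$ is joined to $[e]$ by a line in $\CY(\Fh,\eta)$. Otherwise,
projection from $[e]$ maps $\CY(\Fh,\eta)$ bijectively, and so
homeomorphically, onto the set of points of $\bP(\Fh/ke)$ whose lifts have
$p$th power zero. This set is $\CY(\Fh/ke,\eta')$, where $\eta'$ is the class
of the extension $\Fh\to\Fh/ke$.
\end{proof}

\begin{thm}\label{unip}
Let $p$ be odd and let $G\neq1$ be a unipotent finite group scheme.
\begin{itemize}
\item[(a)] If $\Pi(G)$ is a point, then $T(G)\cong\bZ/2$. Otherwise $T(G)$ is
free abelian of finite rank.
\item[(b)] If $G$ is infinitesimal, then $T(G)$ is generated by $\Omega(k)$.
\end{itemize}
\end{thm}

\begin{proof}
For $p$-groups, (a) is due to Carlson and Th\'evenaz \cite{CT1}. So assume
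that $G^0\neq1$. The subgroups $H$ of Proposition \ref{detect} have
$\dim\Pi(H)\geq1$ and $T(H)\cong\bZ$. If $\Pi(G)$ is a point, then there are
none, and $T(G)\to T(Z)\cong\bZ/2$ is an isomorphism. Otherwise some
elementary subgroup scheme $\CE$ has a $p$-point not in the class of $z$.
Then $\CE Z$ is abelian and $T(\CE Z)\cong\bZ$. So a torsion class in $T(G)$
is trivial on $Z$, and it is zero by Proposition \ref{detect}. With Theorem
\ref{fg}, this proves (a).

For (b), let $M$ be endotrivial. Replacing $M$ by $\Omega(M)$ if necessary,
we assume that it is trivial on $Z$. Let $\eta\in\HHH^2(G/Z,k)$ be the class
of the extension $G$, pushed out to $\bG_a$, and put
$\CY=\CY(\Lie(G/Z),\eta)$. A nonzero $y\in\Lie(G/Z)$ with $y^{[p]}=0$
determines a subgroup $\bG_{a(1)}$ of $G/Z$. Let $H_y$ be its preimage in
$G$.

If $\eta(y)=0$, then $H_y$ is $\bG_{a(1)}^2$ or $\bG_{a(2)}$ by Lemma
\ref{normal}. Conversely, if $H_y$ is as in Proposition \ref{detect}(b), then
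$k(H_y/Z)$ is an algebra retract of $kH_y$, so inflation to $H_y$ is
injective. Since $\eta$ inflates to zero, $\eta(y)=0$. Thus the $H_y$ with
$[y]\in\CY$ include all subgroups that can occur in Proposition \ref{detect}.

For $[y]\in\CY$ we have $M|_{H_y}\cong\Omega^{n(y)}(k)\oplus\proj$ for a
unique integer $n(y)$, which is even. Let $n$ be even. By Lemma \ref{hat},
$n(y)=n$ if and only if $z^{p-1}\Omega^{-n}(M)$ is free along $y$. This is an
open condition on $y$. By Lemma \ref{conn}, there is an even $n$ with
$n(y)=n$ throughout $\CY$. Proposition \ref{detect} now shows that
$\Omega^{-n}(M)$ is trivial.
\end{proof}

\begin{rem}
Both parts fail for $p=2$. The subalgebra $A(1)$ of the Steenrod algebra is
the group algebra of an infinitesimal unipotent group scheme whose support
variety is a curve. The joker module \cite{AP} is endotrivial of order two.
\end{rem}

\section{Frobenius kernels of maximal unipotent subgroups}

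In this section and the next, $G$ is a semisimple, simply connected algebraic
group, unless we say otherwise. Let $T$ be a maximal torus, $\Phi$ the root
system, and $B=TU$ and $B^-=TU^-$ the Borel subgroups for the positive and
negative roots. The root subgroups are $U_\beta$, with root vectors
$e_\beta$. A subscript $r$ denotes the $r$th Frobenius kernel.

For $G=SL_3$ and $p=2$, let $V$ be the natural module. A nonzero $3\times3$
matrix of square zero has Jordan type $[2]+[1]$, so $V$ is endotrivial over
$G_1$.

\begin{thm}\label{Ur}
The group $T(U_r)$ is generated by $\Omega(k)$, unless $G=SL_3$, $p=2$ and
$r=1$. In that case it is free abelian on $\Omega(k)$ and $V$.
\end{thm}

\begin{proof}
By Theorem \ref{unip} we may assume that $p=2$. Let $\alpha_0$ be the highest
root of a component of $\Phi$, and put $Z=(U_{\alpha_0})_1$. Every
endotrivial $U_r$-module $M$ is trivial on $Z$. We claim that $M$ is trivial
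on $U_r$ if it is trivial on each $(U_\beta)_rZ$. (Compare the criterion for
injectivity in \cite{CPS}.)

Suppose that $M$ is nontrivial. By Lemmas \ref{rigid} and \ref{hat}, the
support of $\hat M$ in $\Pi(U_r/Z)$ is closed, nonempty and $T$-stable. So it
contains a $T$-fixed point. This point comes from a homomorphism
$\phi:\bG_{a(r)}\to U_r/Z$ whose $T$-conjugates are all obtained from $\phi$
by rescaling $\bG_{a(r)}$. The root coordinates $x_\beta$, for
$\beta\neq\alpha_0$, and $x_{\alpha_0}^p$ generate $k[U_r/Z]$. Suppose that
two of these coordinates, of weights $\gamma$ and $\gamma'$, pull back under
$\phi$ to polynomials involving $x^m$ and $x^{m'}$. Then $m'\gamma=m\gamma'$,
so the coordinates are the same. Hence $\phi$ lands in the image of a single
$(U_\beta)_r$, and the claim follows from Lemma \ref{hat}.

Let $r\geq2$. After a shift by a power of $\Omega$, we may assume that $M$ is
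trivial on $C=(U_{\alpha_0})_r$. The group $(U_\beta)_rC$ is abelian, and
$T((U_\beta)_rC)\to T(C)\cong\bZ$ is an isomorphism by Theorem
\ref{known}(d). So $M$ is trivial by the claim.

Let $r=1$, and assume, as we may, that $\Phi\neq A_1$. For
$\beta\in\Phi^+\setminus\{\alpha_0\}$, define $n_\beta$ by
$M|_{(U_\beta)_1Z}\cong\Omega^{n_\beta}(k)\oplus\proj$. By the claim, $[M]$
is determined by the $n_\beta$, and it is a syzygy of $k$ if they are all
equal. If $[e_\beta,e_\gamma]=0$, then $n_\beta=n_\gamma$ by Theorem
\ref{known}(d). When $\Phi$ is reducible, we take $\gamma$ to be the highest
root of another component, and we are done.

Otherwise, choose a simple root $\alpha$ for which $\gamma=\alpha_0-\alpha$
is a root. Comparing heights shows that $e_\gamma$ commutes with $e_\beta$
for all positive $\beta\neq\alpha$. So the $n_\beta$ are all equal, unless
$[e_\alpha,e_\beta]\neq0$ for every positive $\beta\neq\alpha,\alpha_0$. In
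that case $\Phi^+\setminus\{\alpha\}$ is a single $\alpha$-string. Then
$|\Phi^+|\leq5$, and $\Phi$ is $A_2$ or $B_2$. Type $B_2$ is excluded because
there $[e_\alpha,e_\gamma]=\pm2e_{\alpha_0}=0$.

In type $A_2$, the pair $(n_{\alpha_1},n_{\alpha_2})$ embeds $T(U_1)$ in
$\bZ^2$. The two entries have the same parity, since
$\dim M\equiv(-1)^{n_\beta}$ modulo $4$. The modules $\Omega(k)$ and $V$ give
$(1,1)$ and $\pm(1,-1)$, which form a basis for the lattice of such pairs.
\end{proof}

\section{Frobenius kernels of reductive groups}

We use the theory of $G_rT$-modules from \cite[II.9--11]{Jan}. Let $\rho$ be
the half sum of the positive roots, and let $\hgt$ be the linear function on
weights with value $1$ on the simple roots. Dominant weights have nonnegative
height. The module $Z(\mu)=kG_r\otimes_{kB_r}\mu$ has highest weight $\mu$
and is free of rank one over $U_r^-$. The Steinberg module
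$\St_r=Z((p^r-1)\rho)$ is projective and injective. The character of an
indecomposable projective module for $B_rT$ or $B^-_rT$ is a translate of
$\ch\St_r$.

Call a $G_rT$-module \emph{symmetric} if it is isomorphic to its twists by
all elements of $N_G(T)$. Every $G$-module is symmetric, and so is a tensor
product of symmetric modules. The group $\CG$ in the next proof is familiar
from the theory of $G$-stable modules; see \cite{PS}.

\begin{lemma}\label{sym}
Every indecomposable endotrivial $G_r$-module $M$ extends to a symmetric
$G_rT$-module.
\end{lemma}

\begin{proof}
Let $\psi$ be the representation afforded by $M$, and put
\[
\CG=\{(g,a)\in G\times GL(M)\mid a\psi(x)=\psi({}^gx)a
\text{ for all }x\in kG_r\}.
\]
By Lemma \ref{rigid}, the spaces $\Hom_{G_r}(M,M^g)$ have constant dimension
and contain isomorphisms. They form a vector bundle on $G$ in which $\CG$ is
open. So $\CG$ is a smooth connected extension of $G$ by
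$\operatorname{Aut}_{G_r}(M)=\bG_m\times R$, where
$R=1+\operatorname{Rad}\operatorname{End}_{G_r}(M)$. Since $G$ is simply
connected, the central extension $\CG/R$ is $G\times\bG_m$. Let $\CG'$ be the
preimage in $\CG$ of the factor $G$.

The homomorphism $\iota:G_r\to\CG$, $x\mapsto(x,\psi(x))$, lands in $\CG'$,
because $G_r$ has no nontrivial characters. The preimage of $T$ in $\CG'$ is
$R\rtimes T'$, for a torus $T'$ which maps isomorphically to $T$. The group
$R$ is filtered by vector groups with linear action, and $T_r$ is linearly
reductive. So $\iota(T_r)$ is $R$-conjugate into $T'$, and we may assume that
$\iota(T_r)\subseteq T'$. Then the actions of $G_r$ and $T'$ make $M$ a
$G_rT$-module. By conjugacy of maximal tori, each $n\in N_G(T)$ has a lift
$(n,a)\in\CG'$ which normalizes $T'$. The map $a$ is an isomorphism from $M$
to its twist by $n$.
\end{proof}

\begin{prop}\label{borel}
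Let $M$ be a symmetric $G_rT$-module with $M|_{B_rT}\cong k\oplus\proj$. Then
$M\cong k\oplus\proj$.
\end{prop}

\begin{proof}
By the Krull--Schmidt theorem we may assume that $M$ has no projective
summands. By symmetry, $M|_{B_r^-T}\cong k\oplus\bigoplus_iZ(\mu_i)$. So
\[
\ch M=1+f\cdot\ch\St_r,\qquad f=\sum_ie^{\mu_i-(p^r-1)\rho},
\]
and $f$ is invariant under the Weyl group. We must show that $f=0$.

If not, let $\sigma$ be a weight of maximal height in $f$. It is dominant,
and $\mu=\sigma+(p^r-1)\rho$ has maximal height among the weights of $M$. So
a generator of weight $\mu$ of a $B_r^-T$-summand $Z(\mu)$ is fixed by $U_r$.
This gives an injective $G_rT$-homomorphism $Z(\mu)\to M$.

Write $\sigma=\sigma^0+p^r\sigma^1$, with $\sigma^0$ a $p^r$-restricted
weight and $\sigma^1$ dominant. Let
\[
P=\St_r\otimes L(\sigma^0)\otimes p^r\sigma^1,
\]
an injective $G_rT$-module. By the tensor identity, $P$ has a filtration
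which begins with the submodule $Z(\mu)$. Its factors are the $Z(\nu)$ with
$\nu=(p^r-1)\rho+\gamma+p^r\sigma^1$, for $\gamma$ a weight of $L(\sigma^0)$.
Now $\hgt\gamma\geq-\hgt\sigma^0$, and $(p^r-1)\rho-\sigma^0$ is dominant.
Hence $\hgt\nu\geq0$, and
\[
\Ext^1_{G_rT}(Z(\nu),M)\cong\Ext^1_{B_rT}(\nu,M)\cong\Ext^1_{B_rT}(\nu,k)=0 .
\]
The last group vanishes because in a nonsplit extension $U_r$ would have to
raise the weight $\nu$ to $0$.

So the embedding $Z(\mu)\to M$ extends to $P$. The extension is injective on
an injective hull of $Z(\mu)$ in $P$. This gives $M$ a projective summand, a
contradiction.
\end{proof}

For $G=SL_2$ we identify weights with integers. The Weyl module $V(p^r)$ is
endotrivial over $G_r$ \cite[Theorem 7.3]{CN1}. A vector of lowest weight
generates a free $U_r$-submodule of codimension one. So $V(p^r)|_{B_rT}$ is
the sum of a projective module and the character of weight $p^r$.

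\begin{thm}\label{Gr}
Let $G$ be semisimple and simply connected, and let $r\geq1$.
\begin{itemize}
\item[(a)] If $\rank G\geq2$, then $T(G_r)\cong\bZ$, generated by
$\Omega(k)$, unless $G=SL_3$, $p=2$ and $r=1$. In that case $T(G_1)$ is free
abelian on $\Omega(k)$ and $V$.
\item[(b)] If $G=SL_2$, then $T(G_r)$ is generated by $\Omega(k)$ and
$V(p^r)$. It is isomorphic to $\bZ^2$ if $r\geq2$, to $\bZ\oplus\bZ/2$ if
$r=1$ and $p$ is odd, and to $\bZ$ if $p^r=2$.
\end{itemize}
\end{thm}

\begin{proof}
The restriction $T(G_r)\to T(U_r)$ is surjective by Theorem \ref{Ur}. Let $M$
be an indecomposable module in its kernel, and give $M$ a symmetric
$G_rT$-structure. A maximal free $U_r$-submodule of $M$ can be generated by
weight vectors. So $M|_{B_rT}\cong\lambda\oplus\proj$ for some weight
$\lambda$.

Let $s$ be a simple reflection. Since $\ch M$ is $s$-invariant,
$e^\lambda-e^{s\lambda}$ is divisible by $\ch\St_r$. Up to a unit,
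\[
\ch\St_r=\prod_{\beta\in\Phi^+}(1+e^\beta+\dots+e^{(p^r-1)\beta}).
\]
Regard characters as functions on a complex torus. Then
$e^{\lambda-s\lambda}$ equals $1$ wherever $e^\beta$ is a primitive $p^r$th
root of unity. It follows that $\lambda-s\lambda\in p^r\bZ\beta$ for every
$\beta\in\Phi^+$.

If $\rank G\geq2$, this forces $s\lambda=\lambda$ for all $s$, so
$\lambda=0$. Then $M\cong k$ by Proposition \ref{borel}. Hence
$T(G_r)\cong T(U_r)$, and (a) follows from Theorem \ref{Ur}.

If $G=SL_2$, we obtain $\lambda=mp^r$ for some $m\in\bZ$. Proposition
\ref{borel} applies to $M\otimes V(p^r)^{\otimes(-m)}$, where negative powers
are powers of the dual. So the kernel of restriction is generated by
$V(p^r)$. Suppose that $N=V(p^r)^{\otimes m}$ is trivial on $G_r$. Then the
Tate cohomology group $\widehat\HHH^0(G_r,N)$ is a one dimensional
$G$-module, and so has weight $0$. It maps isomorphically to
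$\widehat\HHH^0(U_r,N)$, which has weight $mp^r$. Hence $m=0$, and the kernel
is infinite cyclic.

Finally, $T(U_r)$ is $\bZ$, $\bZ/2$ and $0$ in the three cases of (b). In the
second case the extension is split by the self-dual module $L(p-2)$, which
has Jordan type $[p-1]$ at every $\pi$-point.
\end{proof}

\begin{cor}\label{red}
Let $G$ be a connected reductive group which is not a torus, and let
$\tilde G$ be the simply connected cover of its derived group. Then
$T(G_r)\cong X(G_r)\oplus T(\tilde G_r)$, where $X(G_r)$ is the character
group of $G_r$.
\end{cor}

\begin{proof}
Let $N$ be the image of $\tilde G_r$. It is normal in $G_r$, and both $G_r/N$
and the kernel of $\tilde G_r\to N$ are diagonalizable. So projectivity and
endotriviality over $G_r$ can be tested on $\tilde G_r$.

Suppose that $M$ is trivial on $\tilde G_r$, and hence on $N$. The map
$M^N\to\widehat\HHH^0(N,M)$ is a split surjection of $G_r/N$-modules onto a
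character $\chi$. The resulting map $\chi\to M$ has a cokernel which is
projective over $N$, and so over $G_r$. Since $\tilde G_r$ has no nontrivial
characters, we obtain an exact sequence
\[
0\longrightarrow X(G_r)\longrightarrow T(G_r)\longrightarrow T(\tilde G_r).
\]
If $\tilde G=SL_2$ with $p$ odd, or $\tilde G=SL_3$ with $p=2$, then the
center of $\tilde G$ is \'etale. So $\tilde G_r$ is a direct factor of $G_r$,
and the last map is split surjective. In the other cases $T(\tilde G_r)$ is
free abelian. It is generated by $\Omega(k)$ and, if $\tilde G=SL_2$ and
$p=2$, by $V(2^r)$. The latter is a $G$-module through the map $G\to PGL_2$.
So the last map is again split surjective.
\end{proof}

Each generator in Theorem \ref{Gr} is represented by a rational $G$-module;
for $\Omega(k)$, take the kernel of $\St_r\otimes\St_r^*\to k$. So, for $G$
semisimple and simply connected, every endotrivial $G_r$-module lifts to $G$
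after a projective summand is added. This was anticipated in the introduction
to \cite{CN2}.

\begin{rem}
For $p=2$ these results differ from three statements in the 2009 preprint of
\cite{CN1}. Type $B_2$ is not exceptional for $T(U_1)$, because a structure
constant vanishes (compare Remark 5.5 there). The group $T((SL_2)_1)$ has no
torsion, because $L(p-2)=k$ (compare Corollary 7.5). The natural module for
$SL_3$ is simple and endotrivial over $G_1$ (compare Theorem 8.3).
\end{rem}

\section{The rank and the Picard group}

Let $G$ be a finite group scheme once more. Balmer's gluing construction
\cite{Bal}, in the form stated in \cite[Theorem 9.1]{CN1}, gives an injective
homomorphism
\[
\beta:\Pic(\Pi(G))\otimes\bZ[1/p]\longrightarrow T(G)\otimes\bZ[1/p].
\]
For finite groups, the next theorem is essentially \cite[Theorem 4.7]{Bal}.

\begin{thm}\label{rank}
Let $G$ be a finite group scheme over any field $k$ of characteristic $p>0$.
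Then $\beta\otimes\bQ$ is an isomorphism, and
\[
\rank T(G)=\rank N^1(\Pi(G)).
\]
\end{thm}

\begin{proof}
Put $X=\Pi(G)$ and $\bar X=\Pi(G_{\bar k})=X\times_k\bar k$. Form $\bW$,
$\tau$, $q$ and $\delta$ for $G_{\bar k}$. We first show that
\[
q^*:N^1(\bar X)\otimes\bQ\longrightarrow(N^1(\bW)\otimes\bQ)^\tau
\]
is an isomorphism. It is injective because $q$ is proper and surjective. For
a line bundle $\CL$ on $\bW$, the norm $\bigotimes_{g\in\tau}g^*\CL$ descends
to $\bW/\tau$. By Proposition \ref{W}, the map $\bW/\tau\to\bar X$ is a
finite universal homeomorphism. Such a map induces an isomorphism on Picard
groups after $p$ is inverted \cite[Lemma 1.4]{Ke}. So $q^*$ is surjective.

Let $[M]\in T^+(G)$. The action of $g\in\tau$ on $M_{\bar k}$ gives an
isomorphism $g^*\CL_M\cong\CL_M$. The group
$\Gamma=\operatorname{Aut}(\bar k/k)$ acts semilinearly on $\bar kG$. It
preserves $\CW$ and commutes with $q$. Since $M$ is defined over $k$, it also
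preserves the class of $\CL_M$. By Proposition \ref{finker} and the
injectivity of $T(G)\to T(G_{\bar k})$, the map $(q^*)^{-1}\delta$ embeds
$T(G)\otimes\bQ$ in $(N^1(\bar X)\otimes\bQ)^\Gamma$.

A line bundle on $\bar X$ is defined over a finite extension of $k$. If its
numerical class is $\Gamma$-invariant, then its norm to $X$ represents a
positive multiple of that class. So $N^1(X)\otimes\bQ$ maps onto
$(N^1(\bar X)\otimes\bQ)^\Gamma$. Therefore
\[
\rank T(G)\leq\rank N^1(X)\leq\dim_\bQ\Pic(X)\otimes\bQ\leq\rank T(G),
\]
where the last inequality holds because $\beta$ is injective. These numbers
are finite, so they are all equal, and $\beta\otimes\bQ$ is bijective.
\end{proof}

In particular, the free abelian group in Theorem \ref{unip}(a) has rank equal
to the Picard number of $\Pi(G)$. The proof also shows that, for every finite
group scheme, a numerically trivial line bundle on $\Pi(G)$ has finite order.

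\section{Open problems}

Theorems \ref{fg} and \ref{rank} determine $T(G)$ up to its torsion subgroup,
which is finite. Over an algebraically closed field, and for $G$ with
$\Pi(G)\neq\varnothing$, a class $[M]\in T^+(G)$ is torsion if and only if
$\CL_M$ is numerically trivial. We have not settled the following two
problems.

\medskip\noindent
(1) Describe the torsion subgroup of $T(G)$ in general. The first case not
covered here or in \cite{CT1} is that of unipotent group schemes in
characteristic two. There the automorphisms $\theta_b$ in the proof of
Proposition \ref{detect} need not exist.

\medskip\noindent
(2) Let $G$ be semisimple and simply connected. Does every indecomposable
endotrivial $G_r$-module lift to $G$, with no projective summand added? This
is what remains, for such $G$, of the first problem in
\cite[Section 10]{CN1}. By Theorem \ref{Gr}(a), in rank at least two and
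outside the exceptional case, it is a question about the modules
$\Omega^n(k)$ alone.

\end{document}
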